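\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newcommand{\RU}{\operatorname{RU}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathcal M}
\newcommand{\step}[2]{\medskip\noindent\textbf{(#1)}\ \emph{#2}\par\smallskip}

\begin{document}

\title[Connect the Sylows!]{Connect the Sylows!\\
Involutions and generic equations in $\omega$-stable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If the $2$-elements of a connected $\omega$-stable group have bounded order,
then its Sylow $2$-subgroups and their normalizers are connected. It follows
that an $\omega$-stable group which is generically of exponent $2^k$ has
exponent $2^k$.\\[4pt]
{\sc R\'esum\'e.} Si les $2$-\'el\'ements d'un groupe $\omega$-stable connexe
sont d'ordre born\'e, ses $2$-sylows et leurs normalisateurs sont connexes.
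Par suite, un groupe $\omega$-stable g\'en\'eriquement d'exposant $2^k$ est
d'exposant $2^k$.
\end{abstract}

\maketitle

In a connected linear algebraic group over an algebraically closed field of
characteristic $2$, the maximal $2$-subgroups are connected, and so are their
normalizers, the Borel subgroups. In any algebraic group, an equation which
holds on a dense open set holds everywhere. Both facts rest on the Zariski
topology.

An $\omega$-stable group has generic points and a connected component, but no
such topology. We prove the following three theorems nonetheless. A
\emph{sylow} is a maximal $2$-subgroup.

\begin{theorem}
Let $G$ be a connected $\omega$-stable group whose $2$-elements have bounded
order. Then its sylows and their normalizers are definable and connected. In
particular, a connected $\omega$-stable group with finite sylows has no
involution.
\end{theorem}

\begin{theorem}
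Let $n$ be a power of $2$. If the generic types of an $\omega$-stable group
$G$ satisfy $x^n=1$, then every element of $G$ does, and $G^\circ$ is
nilpotent.
\end{theorem}

\begin{theorem}
A connected $\omega$-stable group of finite exponent has a normal sylow.
\end{theorem}

Poizat asked whether a stable group which satisfies $x^n=1$ generically must
satisfy it identically. The answer is yes for $n\le3$ (see \cite{Wa97}) and
for soluble-by-finite groups \cite{Wa92,Ja}. For general powers of $2$, the
best result we know is that of Borovik, Burdges and Cherlin \cite{BBC,BBC2},
who treated groups of finite Morley rank. They also proved the last assertion
of Theorem 1 in that setting. The rest of Theorem 1, and Theorem 3, can be read
off in finite rank from the classification of the simple groups of even type
\cite{ABC}. There is no such classification in infinite rank, where to our
knowledge all three statements were open. Theorem 2 settles Poizat's question
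for $\omega$-stable groups and all powers of $2$. It leaves open the other
exponents, and the groups which are merely stable.

We use the result of Poizat and Wagner's note \cite{PW00}.
They show that sylows lift from definable quotients. Having no cardinalities to
count, they climb a chain of definable subgroups of finite exponent, and use
the conjugacy of sylows on the way. We too climb chains, in order to conjugate
one sylow to another, and we keep track of the choices made. If each choice is
a generic point of a homogeneous space of a connected group, then the
normalizer of a sylow must be connected. The use of connectedness against
definable maps built from two involutions comes from \cite{BBC}, where it is
adapted from the theory of black box groups \cite{Br}. The induction on
intersections of sylows is modelled on Alperin's \cite{Al}.

\medskip

We work in a large saturated model of an $\omega$-stable theory, with
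imaginaries, and identify a definable subgroup with its canonical parameter.
General facts on stable groups are in \cite{Po,Wa97}. Among them are the
descending chain condition on definable subgroups, and the bound on the length
of chains of intersections of uniformly definable subgroups. We write $d(X)$
for the smallest definable subgroup containing $X$. A \emph{$2$-torus} is a
divisible abelian $2$-group. From \cite{PW93,PW00} we take the following, for
any definable group $G$.
\begin{itemize}
\item The sylows are conjugate, locally finite and nilpotent-by-finite.
\item If $H$ is normal and definable, the sylows of $G/H$ are the images of
those of $G$.
\item A sylow $S$ has a normal $2$-torus $T$, possibly trivial, such that $S/T$
has finite exponent and $C_S(T)$ has finite index in $S$. If $T$ is trivial,
$S$ is definable.
\end{itemize}
Call $G$ \emph{bounded} if its sylows have finite exponent. This property
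passes to definable subgroups and quotients. A definable $2$-subgroup $S$ of a
bounded group is a sylow exactly when $N(S)/S$ has no involution, so our
theorems do not depend on the model.

By Macintyre's theorem on abelian groups, $d(x)^\circ$ is divisible for every
$x$. In a bounded group it therefore has no involution. Then $x$ is, in a
unique way, a product $cr$ of commuting elements such that $c$ is a $2$-element
and $d(r)$ has no involution. We call $c$ the \emph{$2$-part} of $x$. We have
$d(x)=\langle c\rangle\times d(r)$, and $r$ has a unique square root $s$ in
$d(r)$. The elements $c$, $r$, $s$ are definable over $x$. If $x=ij$ is a
product of two involutions, then both invert $d(x)$, and
\begin{equation}\label{dih}
j=ics^2=(ic)^s .
\end{equation}
So either $c=1$ and $s$ conjugates $i$ to $j$, or the involution of
$\langle c\rangle$ commutes with $i$ and $j$.

Theorem 2 requires a version of Theorem 1 in which ``finite'' is replaced by
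``of small Lascar rank''. So fix an ordinal $\alpha$; for Theorems 1 and 3 one
may take $\alpha=0$. An element $e$ is \emph{small} over $B$ if
$\RU(e/B)<\omega^\alpha$, and a definable homogeneous space is small if its
rank is less than $\omega^\alpha$. We shall use freely Lascar's inequalities
\[
\RU(a/Bb)+\RU(b/B)\le\RU(ab/B)\le\RU(a/Bb)\oplus\RU(b/B).
\]
A definable group $G$ has a smallest definable subgroup $G^*$ with $G/G^*$
small, and is \emph{$\alpha$-connected} if $G=G^*$. The group $G^*$ is normal
and $\alpha$-connected, and it contains every $\alpha$-connected subgroup of
$G$. Quotients and extensions of $\alpha$-connected groups are
$\alpha$-connected, and a small orbit of such a group is a point. By Berline
and Lascar \cite{BL}, each initial segment of the Cantor normal form of
$\RU(G)$ is the rank of a normal definable subgroup. Hence, if $G$ is
$\alpha$-connected, all exponents in this normal form are at least $\alpha$.

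Call a finite tuple $a$ \emph{clean} over $B$ if every element of $\dcl(Ba)$
which is small over $B$ lies in $\dcl(B)$. If $a$ is clean over $B$ and $b$ is
clean over $Ba$, then every tuple in $\dcl(Bab)$ is clean over $B$. So we may
make finitely many choices, each clean over the preceding ones, and whatever we
define from them is clean over the initial parameters.

\step{I}{Let an $\alpha$-connected group $H$ act transitively on $X$,
everything being defined over $B$. Then a point $a$ of $X$ generic over $B$ is
clean over $B$.}

Write $a=a_0h$, with $h$ generic in $H$ over $Ba_0$; then $a$ and $a_0$ are
independent over $B$. Let $e\in\dcl(Ba)$ be small over $B$. We have
$\RU(H)\le\RU(h/Ba_0e)\oplus\RU(e/Ba_0)$, and the form of $\RU(H)$ forces
$\RU(h/Ba_0e)=\RU(H)$. So $h$ and $e$ are independent over $Ba_0$, which gives
$e\in\acl(Ba_0)$, and then $e\in\acl(B)$. As $H$ is connected, the type of $a$
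over $B$ is stationary. Hence $e\in\dcl(B)$.

\step{II}{Let an $\alpha$-connected group $G$ act transitively on $X$, and let
$x\in X$, everything being defined over a model $\M$. Let $y\in X$ be generic
over $\M$. If $xh=y$ for some $h\in G$ which is clean over $\M y$, then the
stabilizer $K$ of $x$ is $\alpha$-connected.}

The cosets of $K^*$ in $Kh$ form a set which is defined over $\M y$ and is in
definable bijection with $K/K^*$. So $K^*h$ is small over $\M y$, and lies in
$\dcl(\M y)$. Choose $g\in G$ generic over $\M$ with $xg=y$. The element
$e=K^*gh^{-1}$ of $K/K^*$ is small and lies in $\dcl(\M g)$, so it lies in
$\dcl(\M)$ by (I). For $k\in K(\M)$, the element $kg$ has the same type as $g$
over $\M$, and $xkg=y$. An automorphism over $\M$ which sends $g$ to $kg$
therefore fixes $K^*h$ and sends $e$ to $ke$. Hence $k\in K^*$. Since $\M$ is a
model, $K=K^*$.

\medskip

We begin with small sylows. For a bounded group $G$ we write $O_2(G)$ for the
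intersection of its sylows. It is definable, and is the largest normal
$2$-subgroup.

\step{III}{A bounded $\alpha$-connected group with small sylows has no
involution.}

Let $G$ be a counterexample of least rank. The group $O=O_2(G)$ is small, hence
central. Suppose that $G/O$ has no involution. Then each coset of $O$ contains
exactly one element with trivial $2$-part, and this element is definable over
the coset. By (II), $O$ is $\alpha$-connected. So it is trivial, which is
absurd. Thus $G/O$ is again a counterexample of least rank, and we may assume
$O=1$.

Take an involution $i$ in the centre of a sylow $S$, and put $C=C_G(i)$. As
$C\ne G$, the group $C^*$ has no involution. Let $\M$ be a model over which
$G$, $S$ and $i$ are defined. Let $j$ be generic over $\M$ in the conjugacy
class of $i$, and let $c$ be the $2$-part of $ij$. If $c=1$, then by
\eqref{dih} an element of $\dcl(\M j)$ conjugates $i$ to $j$. Then $C=C^*$ by
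(II), which is impossible as $i\in C$. So $\langle c\rangle$ contains an
involution $k=k(i,j)$, which commutes with $i$ and $j$. We have $k\ne i$, for
otherwise $i$ would both centralize and invert $ij$, giving $ij=k=i$. Thus
$V=\langle i,k\rangle$ is a four-group.

The image of $k$ in $C/C^*$ is small, so it lies in $\dcl(\M)$ by (I). For
$a\in C(\M)$, the element $j^a$ has the same type as $j$ over $\M$, and
$k(i,j^a)=k^a$. So the image of $k$ is central in $C/C^*$. A sylow $S'$ of $C$
containing $k$ meets $C^*$ trivially, hence centralizes $k$, and so centralizes
$V$. As $S\le C$, the group $S'$ is a sylow of $G$. Since sylows lift,
$N_G(V)/C_G(V)$ has odd order.

Now let $g\in G$ be generic over $\M j$. Then $i^g$ and $j^g$ are independent
generic points of the class of $i$, so the pairs $(i^g,j^g)$ and $(j^g,i^g)$
have the same type over $\M$, and are clean over $\M$. The conjugacy class of
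the pair $(i^g,k^g)$ is the class of a pair of elements of $S$. It is therefore
small over $\M$, and lies in $\dcl(\M)$. Exchanging the two involutions does
not change $k^g$, so $(j^g,k^g)$ lies in the same class. Hence $i$ and $j$ are
conjugate in $C_G(k)$.

If $c=k$, then \eqref{dih} shows that $j$ is conjugate to $ik$ in $C_G(k)$. If
$c\ne k$, an element of order $4$ of $\langle c\rangle$ conjugates $i$ to $ik$.
In both cases some element fixes $k$ and sends $i$ to $ik$. It induces an
automorphism of order $2$ of $V$, a contradiction.

\medskip

To reach larger sylows, call \emph{unipotent} a definable $\alpha$-connected
$2$-subgroup of a bounded group. Such a subgroup is nilpotent. For $L$ bounded,
let $\U(L)$ be the set of its maximal unipotent subgroups. They are the groups
$S^*$ for $S$ a sylow of $L$. They form a homogeneous space under $L^*$,
defined over the same parameters as $L$.

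\step{IV}{Let $P\ne1$ be unipotent. If $D$ is a proper definable subgroup of
$P$, the centre of $N_P(D)/D$ is not small. The group
$A(P)=\{z\in Z(P):z^2=1\}^*$ is nontrivial. If a $2$-element $k$ normalizes
$P$, then $C_P(k)$ is not small.}

Let $(Z_m)$ be the upper central series of $P$, and take $m$ least with
$Z_m^*\not\le D$. Modulo $Z_{m-1}^*$, each element of $Z_m$ has a small
conjugacy class, and is therefore central. So $[Z_m^*,P]\le Z_{m-1}^*\le D$,
and $Z_m^*D/D$ is a nontrivial $\alpha$-connected central subgroup of
$N_P(D)/D$. In particular $Z(P)$ is not small. Squaring is a nilpotent
endomorphism of $Z(P)$, so its kernel is not small either. Likewise $k-1$ is a
nilpotent endomorphism of $A(P)$, and its kernel is not small.

\step{V}{Let $Q$ be a unipotent subgroup of a bounded group $L$, both defined
over $B$. Then some member of $\U(L)$ containing $Q$ is clean over $B$.}

Let $\widehat Q$ be the intersection of the members of $\U(L)$ which contain
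$Q$. Chains of such intersections have bounded length. The group
$Q_1=\widehat Q^{\,*}$ is defined over $B$ and contains $Q$. If it lies in
$\U(L)$ we are done. If not, choose $Q'$ generic in $\U(N_L(Q_1))$. This choice
is clean by (I), and $Q'>Q_1$ by (IV). Then $\widehat{Q'}>\widehat Q$, and we
start again with $Q'$. The process must stop.

\step{VI}{Let $G$ be bounded and $\alpha$-connected. Then its sylows and their
normalizers are $\alpha$-connected.}

It is enough to show that $N_G(P)$ is $\alpha$-connected for $P\in\U(G)$.
Indeed, if $P=S^*$, then $N_G(P)/P$ has the small sylow $S/P$, and (III) gives
$S=P$.

We use induction on $\RU(G)$. Dividing by $O_2(G)^*$ does not increase the
rank, so we may assume that $O=O_2(G)$ is small, hence central. We may also
assume $P\ne1$. Then nontrivial unipotent subgroups have proper normalizers,
and $2$-elements outside $O$ have proper centralizers. The induction hypothesis
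gives:
\begin{itemize}
\item[$(*)$] If $L$ is a proper definable subgroup and $Q,Q'\in\U(L)$, then
over any parameters defining $L$, $Q$ and $Q'$, some clean element of $L$
conjugates $Q$ to $Q'$.
\end{itemize}
For the elements of $L^*$ which conjugate $Q$ to $Q'$ form a homogeneous space
under the $\alpha$-connected group $N_{L^*}(Q)$, and (I) applies.

Let $P,P'\in\U(G)$, and fix any parameters over which $G$, $P$ and $P'$ are
defined. We shall \emph{pass from $P$ to $P'$}, that is, produce by clean
choices an element which conjugates $P$ to $P'$. By (II), applied to the action
of $G$ on $\U(G)$, this will finish the proof.

Suppose first that $D=(P\cap P')^*$ is nontrivial. We use descending induction
on $\widehat D$, formed in $G$. Note that $\widehat D^{\,*}=D$. If $P=P'$ there
is nothing to do. Otherwise $N_P(D)^*$ and $N_{P'}(D)^*$ strictly contain $D$,
by (IV). Using (V), choose $Q$ and $Q'$ in $\U(N_G(D))$ containing these two
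groups respectively, and then $R\in\U(G)$ containing $Q$. Using $(*)$, choose
$g$ with $Q^g=Q'$. Both $(P\cap R)^*$ and $(R^g\cap P')^*$ strictly contain
$D$, so the induction hypothesis applies to them. We pass from $P$ to $R$, then
to $R^g$ by means of $g$, and then to $P'$.

In general, choose $i$ generic in $A(P)$ and then $j$ generic in $A(P')$. These
are involutions outside $O$. Let $c$ and $s$ be as in \eqref{dih}. If $c\in O$,
then $P'^{\,s^{-1}}$ centralizes $ic$, hence $i$. So $P$ and $P'^{\,s^{-1}}$
both lie in $\U(C_G(i))$, and $(*)$ concludes.

If $c\notin O$, let $k$ be a power of $c$ with $k\notin O$ and $k^2\in O$. As
$i$ inverts $k$, we have $[i,k]\in O$, so $k$ normalizes $C_G(i)$. It lies in a
sylow of $C_G(i)\langle k\rangle$, and thus normalizes a conjugate of $P$
inside $C_G(i)$. By (IV), the members of $\U(C_G(i)\cap C_G(k))$ are
nontrivial. Choose a generic one, $D$. Using (V), choose
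\[
D\le P_1\in\U(C_G(i)),\qquad D\le Q\in\U(C_G(k)),\qquad Q\le R\in\U(G).
\]
The group $P_1$ is conjugate to $P$ in $C_G(i)$, so it lies in $\U(G)$. We pass
from $P$ to $P_1$ by $(*)$, and from $P_1$ to $R$ by the first case. Starting
from $j$ instead of $i$, we obtain in the same way $Q'\in\U(C_G(k))$ and
$R'\in\U(G)$ with $Q'\le R'$, and we pass from $P'$ to $R'$. Finally, $(*)$
provides $g$ with $Q^g=Q'$. Since $R^g\cap R'$ contains $Q'$, the first case
lets us pass from $R^g$ to $R'$. This proves (VI), and with $\alpha=0$ it
proves Theorem 1.

\medskip

The other two theorems need two arguments which are familiar in finite rank
(see \cite{ABC}): Alt{\i}nel's lemma on coprime actions, and the conjugacy of
the involutions of a strongly embedded subgroup. We check that they survive in
infinite rank, using (IV) and (VI) with $\alpha=0$.

\step{VII}{Let a connected elementary abelian $p$-group $E$ act definably on a
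definable group $K$. Suppose that $p=2$ and $K$ has no involution, or that $p$
is odd and $K$ is an elementary abelian $2$-group. Then the action is trivial.}

Otherwise put $F=C_K(E)$, and choose $a\in K\setminus F$ with $E_0=C_E(a)$
maximal. In $K_0=C_K(E_0)$, every element of $E\setminus E_0$ has exactly $F$
as its set of fixed points. As $E/E_0$ is infinite, $E$ has a subgroup $V$ of
order $p^2$ with $V\cap E_0=1$.

Let $p$ be odd, and write $K$ additively. If $W$ runs through the subgroups of
order $p$ of $V$, then
\[
a=pa=\sum_W\sum_{e\in W}a^e-\sum_{e\in V}a^e\in F,
\]
a contradiction.

Let $p=2$ and $V=\langle u,v\rangle$. Square roots exist and are unique in
$K_0$. So each $x\in K_0$ is uniquely a product $fy$, with $f\in F$ and $y$
inverted by $v$: take for $y$ the square root of $(x^v)^{-1}x$. Suppose that
$u$ inverts $x$. Then $f\cdot y^u$ and $f^{-1}\cdot(fy^{-1}f^{-1})$ are two
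such decompositions of $x^{-1}$, so $f=1$. Thus $v$ also inverts $x$. Hence
$uv$ fixes $x$, so $x\in F$, and $x=1$. Now $u$ inverts $(a^u)^{-1}a$, so
$a^u=a$, again a contradiction.

\step{VIII}{Let $G$ be bounded and connected, with a sylow $S$ which is not
normal. Then there are a definable subgroup $M$ of $N_G(S)$ and an infinite
definable elementary abelian section $A$ of $S$, such that $M$ is transitive on
the involutions of $A$, while $M\cap S$ acts trivially on $A$.}

Let $D=S\cap S'$ be maximal among the intersections of two distinct sylows, and
put $N=N_G(D)$ and $M=N\cap N_G(S)$. The sylows are connected. By (IV), the
elements of order at most $2$ in the centre of $N_S(D)/D$ form an infinite
group $A$, and $N_{S'}(D)/D$ contains an involution $w$.

By maximality of $D$, for each involution $u$ of $N/D$ the preimage of
$\langle u\rangle$ lies in a unique sylow of $G$. Commuting involutions give
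the same sylow. So no involution of $N/D$ commutes both with $w$ and with an
involution of $A$. By \eqref{dih}, all involutions of $A$ are conjugate to $w$,
hence to each other, under $N$. An element of $N$ which sends one of them to
another must normalize $S$. This proves (VIII).

\medskip

Theorem 3 follows. If its sylow $S$ were not normal, $M/C_M(A)$ would be
infinite. It is a section of $N_G(S)/S$, so it has finite odd exponent. By
Reineke's theorem it has an infinite definable abelian subgroup, and hence an
infinite connected elementary abelian $p$-subgroup with $p$ odd. This
contradicts (VII).

\medskip

We come to Theorem 2. Jaber \cite{Ja} has shown that in a nilpotent-by-finite
stable group, an equation which holds generically holds everywhere. So it is
enough to prove that \emph{a connected group $G$ whose generic is a $2$-element
is a $2$-group}. We use induction on $\RU(G)$.

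Let $\omega^\alpha m$ be the leading term of $\RU(G)$; from now on we use this
$\alpha$. Then $H=G^*$ has rank $\omega^\alpha m$, and $G/H$ is a $2$-group by
induction. Let $S$ be a sylow of $G$. Since sylows lift, $G=HS$. For a rank
below $\omega^{\alpha+1}$, write $\dim$ for the coefficient of $\omega^\alpha$.
This dimension is additive by Lascar's inequalities, and ``small'' means ``of
dimension $0$''. We work over a model $\M$ over which the definable groups
introduced below are defined.

We first show that $G$ is bounded, adapting an argument of Burdges and Cherlin
\cite[\S1]{BC}. Suppose that the $2$-torus $T$ of $S$ is nontrivial. The
$2$-torsion of the divisible group $d(T)$ is a $2$-torus normalized by $S$, so
it lies in $S$ and equals $T$. Every $2$-torus lies in a conjugate of $T$, and
$T\le T^g$ forces $d(T)=d(T)^g$. So $T$ is a maximal $2$-torus of $G$. For each
$l$, the group $T_l=\{t\in T:t^{2^l}=1\}$ is definable. It is small, being the
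kernel of a surjective endomorphism of $d(T)$. Put $N=N_G(d(T))$ and
$C=C_G(T)^\circ$. The group $N^*$ centralizes every $T_l$, so $\dim N=\dim C$.
Moreover $T\le C$. As $C_S(T)$ has finite index in $S$ and $G$ is connected,
$G=HC$.

Let $y$ be generic in $C$ over $\M$, and let $q$ be the index of $d(y)^\circ$
in $d(y)$. If $t\in T_l$ is independent from $y$ over $\M$, then $yt$ has the
same type as $y$ over $\M$. Since $(yt)^{2^l}=y^{2^l}$, we also have
$d(yt)^\circ=d(y)^\circ$. Hence $(yt)^q\in d(y)^\circ$, and so
$t^q\in d(y)^\circ$. Every element of $T_l$ is a product of two such elements
$t$, and $T$ is divisible. Therefore $T\le d(y)^\circ$. By maximality, $T$ is
the $2$-torsion of $d(y)^\circ$. In particular $y$ has infinite order.

Take $h$ generic in $H$ over $\M y$, and put $z=y^h$. The canonical parameter
$e$ of $d(T)^h$ is definable over $\M z$, by what we have just seen, and also
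over $\M h$. So
\begin{align*}
\dim(z/\M)&=\dim(z/\M e)+\dim(e/\M)\\
&\ge\dim(z/\M h)+\dim H-\dim(N\cap H)\\
&=\dim C+m-\dim N=m.
\end{align*}
The image $\bar z$ of $z$ in $G/H$ is that of $y$, so it is generic in the
small group $G/H$. It follows that $\RU(z/\M\bar z)\ge\omega^\alpha m$, and
\[
\RU(z/\M)\ge\omega^\alpha m+\RU(G/H)=\RU(G).
\]
Thus $z$ is generic in $G$ and has infinite order, a contradiction.

So $G$ is bounded, and $S$ is connected by Theorem 1. The group $P=S\cap H$ is
a sylow of $H$. By (VI), the group $K=N_H(P)/P$ is $\alpha$-connected, and it
has no involution. The group $S$ acts on $K$. If $S/C_S(K)$ were nontrivial, it
would contain an infinite connected elementary abelian $2$-group, contrary to
(VII). So $[S,N_H(P)]\le P$, and $N_H(P)$ normalizes $S$.

The generic element of $G$ lies in a conjugate of $S$. Additivity of the
dimension gives
\[
\dim G\le\dim S+\dim G-\dim N_G(S),
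\]
whence $\dim N_H(P)\le\dim N_G(S)\le\dim S=\dim P$. Thus $K$ is small, and
therefore trivial: $P$ is its own normalizer in $H$. By (VIII), $P$ is then
normal in $H$. So $H=P$ and $G=S$, which proves Theorem 2.

\medskip

The bound on the orders in Theorem 1 cannot be dropped: the sylows of
$\mathrm{PGL}_2(\mathbb C)$ are extensions of a $2$-torus by a group of order
$2$, and their definable hulls are disconnected. The step which fails there is
\eqref{dih}. A generic product $ij$ has two square roots in $d(ij)$, and no
clean choice tells them apart.

\begin{thebibliography}{99}

\bibitem{Al} J.~L. Alperin, \emph{Sylow intersections and fusion}, J. Algebra
\textbf{6} (1967), 222--241.

\bibitem{ABC} T. Alt{\i}nel, A.~V. Borovik and G. Cherlin, \emph{Simple groups
of finite Morley rank}, Math. Surveys Monogr. 145, Amer. Math. Soc., 2008.

\bibitem{BL} Ch. Berline and D. Lascar, \emph{Superstable groups}, Ann. Pure
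Appl. Logic \textbf{30} (1986), 1--43.

\bibitem{BBC} A. Borovik, J. Burdges and G. Cherlin, \emph{Involutions in
groups of finite Morley rank of degenerate type}, Selecta Math. (N.S.)
\textbf{13} (2007), 1--22.

\bibitem{BBC2} A. Borovik, J. Burdges and G. Cherlin, \emph{Simple groups of
finite Morley rank of unipotent type}, in: Algebra, Logic, Set Theory, College
Publications, London, 2007.

\bibitem{Br} J.~N. Bray, \emph{An improved method for generating the
centralizer of an involution}, Arch. Math. \textbf{74} (2000), 241--245.

\bibitem{BC} J. Burdges and G. Cherlin, \emph{Semisimple torsion in groups of
finite Morley rank}, J. Math. Log. \textbf{9} (2009), 183--200.

\bibitem{Ja} K. Jaber, \emph{\'Equations g\'en\'eriques dans un groupe stable
nilpotent}, J. Symbolic Logic \textbf{64} (1999), 761--768.

\bibitem{Po} B. Poizat, \emph{Groupes stables}, Nur al-Mantiq wal-Ma'rifah,
Villeurbanne, 1987.

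\bibitem{PW93} B. Poizat and F.~O. Wagner, \emph{Sous-groupes p\'eriodiques
d'un groupe stable}, J. Symbolic Logic \textbf{58} (1993), 385--400.

\bibitem{PW00} B. Poizat and F.~O. Wagner, \emph{Liftez les Sylows! Une suite
\`a ``Sous-groupes p\'eriodiques d'un groupe stable''}, J. Symbolic Logic
\textbf{65} (2000), 703--704.

\bibitem{Wa92} F.~O. Wagner, \emph{\`A propos d'\'equations g\'en\'eriques},
J. Symbolic Logic \textbf{57} (1992), 548--554.

\bibitem{Wa97} F.~O. Wagner, \emph{Stable groups}, London Math. Soc. Lecture
Note Ser. 240, Cambridge Univ. Press, 1997.

\end{thebibliography}

\end{document}
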